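\documentclass[11pt,a4paper]{amsart}
\usepackage[centering, margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Counting Modular Links with Prescribed Linking Numbers}
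\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Closed geodesics on the modular surface lift to knots in the complement of a trefoil. Sarnak and Mozzochi counted the modular knots having a prescribed linking number with this trefoil. We solve the corresponding problem for the linking numbers of modular knots with one another. Among knots of length at most $T$, these numbers have Gaussian fluctuations of size $6T\sqrt{\log T}/\pi^2$ about $3T^2/2\pi^2$, and the linking numbers between the components of a random modular link are asymptotically independent. We prove this in local form, which gives an asymptotic formula for the number of modular links with a prescribed linking matrix. As an application, we find the distribution of the $4$-rank of the homology of their double branched covers.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Modular Knots and Their Linking Numbers}

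Let $\Gamma \coloneqq \PSL_2(\Z)$. The unit tangent bundle $\Gamma \backslash \PSL_2(\R)$ of the modular surface is homeomorphic to the complement of a trefoil in $S^3$. A primitive hyperbolic conjugacy class $A$ of $\Gamma$ determines a closed orbit of the geodesic flow of length
\[\ell(A) \coloneqq 2 \arcosh \frac{|\tr A|}{2},\]
and hence an oriented knot in $S^3$, called a \emph{modular knot}. Several distinct classes determine a \emph{modular link}. We write $\Pi(T)$ for the set of primitive hyperbolic classes of length at most $T$. The prime geodesic theorem states that $\#\Pi(T) \sim e^T/T$.

Ghys \cite{Ghy07} proved that the linking number of a modular knot with the trefoil is the Rademacher symbol $\Psi(A)$. The distribution of this integer was then found by means of the Selberg trace formula with a multiplier system.

\begin{theorem}[Sarnak \cite{Sar10}, Mozzochi \cite{Moz13}]
\label{thm:Sarnak}
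For each fixed $m \in \Z$,
\[\#\{A \in \Pi(T) : \Psi(A) = m\} \sim \frac{e^T}{3T^2}\]
as $T \to \infty$. Moreover, the distribution of $\Psi(A)/\ell(A)$ over $\Pi(T)$ converges to the Cauchy distribution of scale $3/\pi$.
\end{theorem}

Ghys also raised the problem of understanding the linking number $\lk(A,B)$ of two modular knots. Duke, Imamo\={g}lu, and T\'{o}th \cite{DIT17} treated the symmetrised version, in which each knot is accompanied by the knot of the inverse class. This version is essentially the intersection number of the two geodesics (see also \cite{Ric21}), and Jung and Sardari \cite{JS23} found the asymptotic size of intersection numbers summed over all geodesics of two given discriminants. Simon \cite{Sim25} gave formul\ae{} for $\lk(A,B)$ itself. For uniformly hyperbolic flows on compact sets, Contreras \cite{Con95} and Coles and Sharp \cite{CS23} found the leading term of the average linking number of two closed orbits.

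To our knowledge, no analogue of either part of Theorem \ref{thm:Sarnak} has been proven for $\lk(A,B)$. The method of Sarnak and Mozzochi does not apply, since $A \mapsto \lk(A,B)$ does not come from a multiplier system. In this paper, we prove analogues of both parts, for links with any fixed number of components.

\subsection{Limit Theorems for Mutual Linking Numbers}

We orient $S^3$ so that modular knots link one another positively. Fix $r \geq 2$ and put $d \coloneqq r(r-1)/2$. Let $\Pi_r(T)$ be the set of $r$-tuples $\mathbf{A} = (A_1,\ldots,A_r)$ of distinct elements of $\Pi(T)$. The \emph{linking matrix} of $\mathbf{A}$ is
\[\lk(\mathbf{A}) \coloneqq (\lk(A_{\alpha},A_{\beta}))_{1 \leq \alpha < \beta \leq r} \in \Z^d.\]
We set
\[\kappa \coloneqq \frac{3}{2\pi^2}, \qquad V_T \coloneqq \frac{6}{\pi^2} T \sqrt{\log T},\]
and for $\mathbf{m} = (m_{\alpha\beta}) \in \Z^d$, we let $z_T(\mathbf{m}) \in \R^d$ be the vector with entries $(m_{\alpha\beta} - \kappa T^2)/V_T$.

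\subsubsection{The Central Limit Theorem}

\begin{theorem}
\label{thm:central}
As $T \to \infty$, the distribution of $z_T(\lk(\mathbf{A}))$ over $\mathbf{A} \in \Pi_r(T)$ converges to the standard Gaussian distribution on $\R^d$.
\end{theorem}

\begin{remark}
The distribution of $T - \ell(A)$ over $\Pi(T)$ is tight, so the centring $\kappa T^2$ may be replaced by $\kappa \ell(A_{\alpha}) \ell(A_{\beta})$.
\end{remark}

\begin{remark}
We treat $\lk(A,B)$ as a degenerate $U$-statistic. This point of view is due to Lalley \cite{Lal14} (see also \cite{CL12}), who studied self-intersection numbers of geodesics on compact surfaces. In constant curvature, these have non-Gaussian fluctuations of size $T$. In our setting, both the factor $\sqrt{\log T}$ and the Gaussian limit come from the cusp. Excursions whose winding numbers lie in a given dyadic subinterval of $[1,T]$ contribute fluctuations of size $T$, and the contributions of distant subintervals are nearly independent.
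\end{remark}

\subsubsection{The Local Limit Theorem}

Our main result refines Theorem \ref{thm:central} to individual linking matrices.

\begin{theorem}
\label{thm:local}
As $T \to \infty$, we have, uniformly for $\mathbf{m} \in \Z^d$, that
\[\#\{\mathbf{A} \in \Pi_r(T) : \lk(\mathbf{A}) = \mathbf{m}\} = \frac{e^{rT}}{T^r (\sqrt{2\pi} V_T)^d} \left(\exp\left(-\frac{|z_T(\mathbf{m})|^2}{2}\right) + o(1)\right).\]
\end{theorem}

\begin{remark}
In particular, for fixed $C$ and large $T$, every $\mathbf{m} \in \Z^d$ with $|z_T(\mathbf{m})| \leq C$ is the linking matrix of a link in $\Pi_r(T)$. We do not obtain a rate of convergence, and outside such a range, Theorem \ref{thm:local} need not give more than an upper bound.
\end{remark}

\subsection{A Topological Application}

In the analogy between knots and primes \cite{Mor12}, linking numbers modulo $2$ correspond to Legendre symbols, and the homology of a double branched cover corresponds to the class group of a quadratic field. Theorem \ref{thm:local} yields a counterpart to the work of Gerth \cite{Ger84} on $4$-ranks of class groups of quadratic fields with a fixed number of ramified primes. Let $\HH(\mathbf{A})$ be the first integral homology group of the double cover of $S^3$ branched over the link determined by $\mathbf{A}$.

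\begin{corollary}
\label{cor:4rank}
As $T \to \infty$, the linking matrices of $\mathbf{A} \in \Pi_r(T)$ equidistribute modulo every fixed positive integer. The proportion of $\mathbf{A} \in \Pi_r(T)$ for which $2\HH(\mathbf{A})/4\HH(\mathbf{A})$ has dimension $s$ over $\Fb_2$ tends to the proportion of symmetric $(r-1) \times (r-1)$ matrices over $\Fb_2$ of corank $s$.
\end{corollary}

\section{Tools}

Throughout, $T$ is large, $e(t) \coloneqq e^{2\pi i t}$, and
\[N \coloneqq \left\lfloor \frac{3 \log 2}{\pi^2} T \right\rfloor, \qquad g \coloneqq \lceil (\log T)^2 \rceil.\]
The letter $c$ denotes a positive absolute constant whose value may change. An event holds \emph{with overwhelming probability} if its probability is $1 - O_B(T^{-B})$ for every $B > 0$.

\subsection{Linking Numbers and Continued Fractions}

A \emph{word} is a sequence $w = (a_1,\ldots,a_{2n})$ of positive integers, called its \emph{digits}, with $n \geq 1$. With $R \coloneqq \begin{psmallmatrix} 1 & 1 \\ 0 & 1 \end{psmallmatrix}$ and $L \coloneqq \begin{psmallmatrix} 1 & 0 \\ 1 & 1 \end{psmallmatrix}$, we put
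\[M(w) \coloneqq R^{a_1} L^{a_2} \cdots R^{a_{2n-1}} L^{a_{2n}} = \prod_{i = 1}^{2n} \begin{pmatrix} a_i & 1 \\ 1 & 0 \end{pmatrix} = \begin{pmatrix} q & q' \\ p & p' \end{pmatrix},\]
so that $p/q = [0;a_1,\ldots,a_{2n}]$. We write $q(w) \coloneqq q$ and $\ell(w) \coloneqq \ell(M(w)) = 2 \log q(w) + O(1)$. A word is \emph{primitive} if it is not a power of a shorter word. Each primitive hyperbolic class is represented by a primitive word, and its representatives are the $n$ rotations of this word by an even number of places.

Let $\Omega(T)$ be the set of words with $\ell(w) \leq T$; these all have $n \leq T$. Primitive words correspond to reduced quadratic irrationals, which were counted by Faivre \cite{Fai92} and, with a power saving, by Boca \cite{Boc07}. As $\Omega(T)$ contains only $O(Te^{T/2})$ imprimitive words, Boca's theorem gives
\begin{equation}
\label{eqn:count}
\#\Omega(T) = \frac{3 \log 2}{\pi^2} e^T + O\left(e^{(1-c)T}\right).
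\end{equation}

Given words $w = (a_1,\ldots,a_{2n})$ and $w' = (b_1,\ldots,b_{2n'})$, we extend them periodically and put
\[x_i \coloneqq [a_i;a_{i+1},\ldots], \qquad y_j \coloneqq [b_j;b_{j+1},\ldots].\]
We use the same notation for the digits and complete quotients of irrational numbers $x = x_1 > 1$ and $y = y_1 > 1$. Define
\[H(x,y) \coloneqq \#\{(k,l) \in \N^2 : 1 \leq k < x, \ 1 \leq l < y, \ (x-k)(y-l) < 1\}.\]

\begin{lemma}
We have that
\begin{equation}
\label{eqn:Hsplit}
H(x,y) = \min\{a_2,b_1\} + \min\{a_1,b_2\} + H_0(x,y),
\end{equation}
where
\[H_0(x,y) \coloneqq \one[a_2 < b_1, \ x_3 < y_2] + \one[a_1 > b_2, \ x_2 > y_3] - 1.\]
If $w$ and $w'$ represent distinct primitive classes, then the linking number of these classes is
\begin{equation}
\label{eqn:lkH}
\lk(w,w') \coloneqq \sum_{i = 1}^{n} \sum_{j = 1}^{n'} H(x_{2i},y_{2j-1}).
\end{equation}
\end{lemma}

\begin{proof}
Every pair counted by $H(x,y)$ has $k = a_1$ or $l = b_1$, and the pair $(a_1,b_1)$ is always counted. If $k = a_1$, then $x - k = 1/x_2$, and the conditions on $l$ are $0 \leq b_1 - l < b_1$ and $b_1 - l < a_2 + 1/x_3 - 1/y_2$. The number of such $l$ is $\min\{b_1, a_2 + \one[x_3 < y_2]\}$. The case $l = b_1$ is symmetric, and \eqref{eqn:Hsplit} follows.

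By \cite{Ghy07}, a modular link is isotopic to the Lorenz link coded by the same cyclic words in $L$ and $R$. By \cite{BW83}, this is the closure of the following braid (compare \cite{Sim25}). Arrange all shifts of the periodic words in lexicographic order, with $L < R$, and join each one by a strand to the word obtained by deleting its first letter. Two strands cross exactly when one word begins with $L$, the other begins with $R$, and deletion reverses their order. The first strand then passes over the second, and all crossings have the same sign. The linking number is therefore the number of crossings between an $L$-strand of $w$ and an $R$-strand of $w'$.

The map $R^{c_0} L^{c_1} R^{c_2} \cdots \mapsto [c_0;c_1,c_2,\ldots]$, where $c_0 \geq 0$, preserves order. It sends the endpoints of the $L$-strands of $w$ to the numbers $1/(x_{2i} - k)$ with $1 \leq k \leq a_{2i}$, and those of the $R$-strands of $w'$ to the numbers $y_{2j-1} - l$ with $1 \leq l \leq b_{2j-1}$. This gives \eqref{eqn:lkH}.
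\end{proof}

We use \eqref{eqn:lkH} to define $\lk(w,w')$ for all pairs of words. By \eqref{eqn:Hsplit} and periodicity,
\begin{multline}
\label{eqn:lkaligned}
\lk(w,w') = \sum_{i,j \text{ odd}} \left(\min\{a_i,b_j\} + \one[a_i < b_j, \ x_{i+1} < y_{j+1}]\right) \\
+ \sum_{i,j \text{ even}} \left(\min\{a_i,b_j\} + \one[a_i > b_j, \ x_{i+1} > y_{j+1}]\right) - nn',
\end{multline}
where $1 \leq i \leq 2n$ and $1 \leq j \leq 2n'$. Let $\lk^{\ast}(w,w')$ be the same expression with each indicator replaced by zero when the first $g$ digits of $x_{i+1}$ and $y_{j+1}$ coincide. In $\lk^{\ast}$, the indicator indexed by $(i,j)$ is determined by the signs of $a_{i+t} - b_{j+t}$ for $0 \leq t \leq g$.

\subsection{The Gauss Measure}

Let $\Pb$ be the probability measure on $(1,\infty)$ with density $1/(x(x+1)\log 2)$. We also write $\Pb$ for products of copies of this measure, and $\Eb$ for the expectation. We need the following classical facts; see \cite{IK02}. The sequence $(x_i)$ is stationary, and
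\[p_k \coloneqq \Pb(a_1 \geq k) = \frac{\log(1 + 1/k)}{\log 2}, \qquad \Eb \log x = \frac{\pi^2}{12 \log 2}.\]
There is some $\varrho < 1$ such that if $E$ depends only on $a_1,\ldots,a_m$ and $E'$ depends only on $x_{m+t}$, with $t \geq 1$, then
\begin{equation}
\label{eqn:mixing}
\Pb(E \cap E') \asymp \Pb(E) \Pb(E') \quad \text{and} \quad \Pb(E \cap E') = \left(1 + O(\varrho^t)\right) \Pb(E) \Pb(E').
\end{equation}
The set $[w]$ of numbers whose expansion begins with $w$ has measure $\Pb[w] \asymp q(w)^{-2}$, and on it, $x_1 \cdots x_{2n} \asymp q(w)$. Prescribing the first $m$ digits confines $x$ to an interval of length and measure $O(2^{-m})$.

We call an integrable function $F(x,y)$ \emph{degenerate} if its integral in either variable vanishes. The next lemma accounts for the constant $\kappa$ and for the absence of fluctuations of size $T^{3/2}$.

\begin{lemma}
\label{lem:degenerate}
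Let $\lambda(x) \coloneqq \log(x_1 x_2)$. Then the function
\[h(x,y) \coloneqq H(x,y) - \frac{6}{\pi^2} \lambda(x) \lambda(y)\]
is degenerate.
\end{lemma}

\begin{proof}
For $u > 0$, the expected number of $l \geq 1$ for which $0 < y - l < u$ is
\[\frac{1}{\log 2} \int_{0}^{u} \sum_{l = 1}^{\infty} \frac{dt}{(t+l)(t+l+1)} = \frac{\log(1+u)}{\log 2}.\]
Taking $u = 1/(x-k)$ and summing over $k$, we find that
\[\int H(x,y) \, d\Pb(y) = \frac{1}{\log 2} \sum_{k = 1}^{a_1} \log \frac{x-k+1}{x-k} = \frac{\lambda(x)}{\log 2}.\]
The result follows, since $\Eb \lambda = \pi^2/(6 \log 2)$ and $h$ is symmetric.
\end{proof}

For square-integrable $F$, let $F_m$ be its conditional expectation given the first $m$ digits of both variables, and put
\[\|F\|_{\ast} \coloneqq \sum_{m = 1}^{\infty} m \|F_m - F_{m-1}\|_2.\]
For intervals $I,J \subset \N$, let
\[S_F(I,J) \coloneqq \sum_{i \in I} \sum_{j \in J} F(x_{2i},y_{2j-1}).\]
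We abbreviate $S_F([1,\nu],[1,\nu'])$ to $S_F(\nu,\nu')$.

\begin{lemma}
\label{lem:variance}
If $F$ is square-integrable and degenerate, then
\begin{align}
\label{eqn:variance}
\|S_F(I,J)\|_2 & \ll (|I| |J|)^{\frac{1}{2}} \|F\|_{\ast}, \\
\label{eqn:maximal}
\Bigl\| \max_{|\nu - N|, |\nu' - N| \leq T^{2/3}} |S_F(\nu,\nu') - S_F(N,N)| \Bigr\|_2 & \ll T^{\frac{5}{6}} (\log T)^2 \|F\|_{\ast}.
\end{align}
\end{lemma}

\begin{proof}
If $f$ has mean zero and depends only on the first $m$ digits, then \eqref{eqn:mixing} gives
\[|\Eb f(x_i) f(x_{i'})| \ll \min\{1,\varrho^{|i - i'| - m}\} \|f\|_2^2.\]
Thus $f \mapsto \sum_{i \in I} f(x_{2i})$ has norm $O((m|I|)^{1/2})$ on the Hilbert space of such $f$, and likewise in the second variable. The function $F_m - F_{m-1}$ lies in the tensor product of these two spaces, and operator norms are multiplicative under Hilbert space tensor products. Summing over $m$ proves \eqref{eqn:variance}.

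For \eqref{eqn:maximal}, we use the Rademacher--Menshov argument. Consider the strip $[1,T] \times [N - T^{2/3}, N + T^{2/3}]$ and its transpose. The difference in \eqref{eqn:maximal} is a signed sum of $S_F$ over two rectangles, each lying in one of these strips. Each rectangle is a disjoint union of products of dyadic intervals, with at most four of each of $O((\log T)^2)$ shapes. By \eqref{eqn:variance}, the sum of $|S_F|^2$ over all products of a given shape in the two strips has expectation $O(T^{5/3} \|F\|_{\ast}^2)$. We take square roots and sum over the shapes.
\end{proof}

\subsection{Typical Words}

We write $\Pb_T$ and $\Eb_T$ for probability and expectation with respect to independent uniformly random words in $\Omega(T)$. For $\mathbf{w} = (w_1,\ldots,w_r)$, we put $\lk^{\ast}(\mathbf{w}) \coloneqq (\lk^{\ast}(w_{\alpha},w_{\beta}))_{\alpha < \beta}$. Since $1/\#\Omega(T) \ll \Pb[w]$ for all $w \in \Omega(T)$, every set $E \subseteq \Omega(T)$ satisfies
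\begin{equation}
\label{eqn:domination}
\Pb_T(E) \ll \sum_{n \leq T} \Pb((a_1,\ldots,a_{2n}) \in E).
\end{equation}

\begin{lemma}
\label{lem:typical}
With overwhelming probability under $\Pb$,
\begin{equation}
\label{eqn:Levy}
\left|\log q(a_1,\ldots,a_{2n}) - \frac{\pi^2 n}{6 \log 2}\right| \leq T^{\frac{3}{5}} \quad \text{for all $n \leq T$.}
\end{equation}
With overwhelming probability under $\Pb_T$, the words $w$ and $w'$ represent distinct primitive classes and satisfy $|n - N|, |n' - N| \leq T^{2/3}$ and $\lk^{\ast}(w,w') = \lk(w,w')$. Uniformly for $\MM \subseteq \Z^d$,
\begin{equation}
\label{eqn:transfer}
\#\{\mathbf{A} \in \Pi_r(T) : \lk(\mathbf{A}) \in \MM\} = \frac{e^{rT}}{T^r} \left((1 + o(1)) \Pb_T(\lk^{\ast}(\mathbf{w}) \in \MM) + O_B(T^{-B})\right).
\end{equation}
\end{lemma}

\begin{proof}
We have that $\log q(a_1,\ldots,a_{2n}) = \sum_{i \leq 2n} \log x_i + O(1)$. Replace each $\log x_i$ by $\min\{g, \log [a_i;a_{i+1},\ldots,a_{i+g}]\}$. This changes the mean of the sum by $o(1)$, and with overwhelming probability it changes the sum by $o(1)$. Now split the indices into residue classes modulo $2g$. By \eqref{eqn:mixing}, the joint law of the terms in one class is within a factor $1 + o(1)$ of the product of their laws. Hoeffding's inequality gives \eqref{eqn:Levy}.

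By \eqref{eqn:count}, a word in $\Omega(T)$ is primitive and has $\ell(w) \geq T - g$ with overwhelming probability. The bound for $n - N$ then follows from \eqref{eqn:domination} and \eqref{eqn:Levy}. Next, if the periodic extensions of $w$ and $w'$ share a string of $g$ digits, then the words themselves share a string of $\lfloor g/3 \rfloor$ digits. For fixed $w$, this has probability $O(T^3 2^{-g/3})$ by \eqref{eqn:domination}. If there is no such string, then the classes are distinct and $\lk^{\ast} = \lk$.

Finally, a class is represented by $n$ words, and $\#\Omega(T)/N \sim e^T/T$. This gives \eqref{eqn:transfer}.
\end{proof}

\subsection{A Bilinear Inequality}

Our last tool is an instance of Weyl differencing, in the symmetrised form that G\"{o}tze \cite{Got79} used for quadratic statistics.

\begin{lemma}
\label{lem:bilinear}
Let $(I_s)$ and $(J_s)$ be finite families of disjoint finite sets, and let $N_s$ be positive integers with $|I_s|,|J_s| \geq N_s$. Let $\e_i$ and $\e_j'$, for $i \in \bigcup_s I_s$ and $j \in \bigcup_s J_s$, be independent $\{0,1\}$-valued random variables with means in $[\frac{1}{5},\frac{1}{2}]$. Suppose that $0 < K_s \leq c_{ij} \leq 3K_s$ and $|\theta| c_{ij} \leq \frac{1}{2}$ for $(i,j) \in I_s \times J_s$. Then for all functions $f,f'$ of modulus at most $1$,
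\[\left|\Eb f(\e) f'(\e') e\Bigl(\theta \sum_s \sum_{i \in I_s} \sum_{j \in J_s} c_{ij} \e_i \e_j'\Bigr)\right| \leq \exp\Bigl(-c \sum_s \min\{1,(\theta K_s N_s)^2\}\Bigr).\]
\end{lemma}

\begin{proof}
We may assume that $\theta \neq 0$. Let $\eta > 0$ be a small absolute constant and put
\[n_s \coloneqq \min\left\{N_s, \max\left\{1, \left\lfloor \frac{\eta}{|\theta| K_s} \right\rfloor\right\}\right\},\]
so that $|\theta| K_s n_s \gg \min\{1, |\theta| K_s N_s\}$. By conditioning on the surplus variables and absorbing the terms that contain them into $f$ and $f'$, we may assume that $|I_s| = |J_s| = n_s$. Two applications of the Cauchy--Schwarz inequality bound the fourth power of the left-hand side by
\[\prod_s \Eb e(\theta D_s), \qquad D_s \coloneqq \sum_{i \in I_s} \sum_{j \in J_s} c_{ij} (\e_i - \tilde{\e}_i)(\e_j' - \tilde{\e}_j'),\]
where tildes denote independent copies. Each factor is the mean of a squared modulus, so it is nonnegative and equal to $\Eb \cos 2\pi\theta D_s$.

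The differences in $D_s$ are independent and symmetric, so $\Eb D_s^2 \gg (K_s n_s)^2$ and $\Eb D_s^4 \ll (K_s n_s)^4$. If $|\theta| K_s n_s \leq \eta$, the inequality $\cos u \leq 1 - u^2/2 + u^4/24$ shows that the factor is at most $1 - c(\theta K_s n_s)^2$. Otherwise $n_s = 1$, and $\eta < |\theta D_s| \leq \frac{1}{2}$ with probability $\gg 1$, so the factor is at most $1 - c$.
\end{proof}

\section{Proof of Theorem \ref{thm:central}}

We first prove a central limit theorem for the Gauss measure and then pass to closed geodesics.

\begin{lemma}
\label{lem:model}
Let $x^{(1)},\ldots,x^{(r)}$ be independent with law $\Pb$. Let $\nu_1,\ldots,\nu_r$ be random integers, possibly depending on the $x^{(\alpha)}$, that lie within $T^{2/3}$ of $N$ with probability $1 - o(1)$. Let $U_{\alpha\beta}$ be the sum $S_h(\nu_{\alpha},\nu_{\beta})$ evaluated at $(x^{(\alpha)},x^{(\beta)})$. Then $(U_{\alpha\beta}/V_T)_{\alpha < \beta}$ converges in distribution to a standard Gaussian vector.
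\end{lemma}

\begin{proof}
Let $\xi_k(a) \coloneqq \one[a \geq k] - p_k$. We apply to \eqref{eqn:Hsplit} the projection $F \mapsto F^{\circ}$ that subtracts the mean in each variable in turn. Since $\min\{a,b\} = \sum_{k \geq 1} \one[a \geq k] \one[b \geq k]$, and $h^{\circ} = h$ by Lemma \ref{lem:degenerate}, we obtain
\[h = h_0 + \sum_{k = 1}^{\infty} h_k, \qquad h_0 \coloneqq \left(H_0 - \frac{6}{\pi^2} \lambda \otimes \lambda\right)^{\circ}, \qquad h_k \coloneqq \xi_k(a_2) \xi_k(b_1) + \xi_k(a_1) \xi_k(b_2).\]
The bounded function $H_0$ is determined by the first $m$ digits of $x$ and $y$ outside a set of measure $O(2^{-m})$. The function $\lambda$ is square-integrable and, for $m \geq 2$, is determined by the first $m$ digits up to $O(2^{-m})$. Hence $\|h_0\|_{\ast} \ll 1$. Moreover,
\begin{equation}
\label{eqn:hknorm}
\Bigl\|\sum_{K_1 \leq k \leq K_2} h_k\Bigr\|_{\ast}^2 \ll \sum_{K_1 \leq k,l \leq K_2} \frac{1}{\max\{k,l\}^2} \ll 1 + \log \frac{K_2}{K_1}.
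\end{equation}

Let $K \coloneqq \exp(\sqrt{\log T})$. With probability $1 - O(1/K)$, none of the first $2T + 1$ digits of any $x^{(\alpha)}$ exceeds $NK$. The terms $k > NK$ then contribute $2\nu_{\alpha} \nu_{\beta} \sum_{k > NK} p_k^2 = o(T)$ to $U_{\alpha\beta}$. For the remaining terms, \eqref{eqn:maximal} and \eqref{eqn:hknorm} allow us to replace $\nu_{\alpha}$ and $\nu_{\beta}$ by $N$. After this, \eqref{eqn:variance} shows that the terms with $0 \leq k < K$ or $N/K < k \leq NK$ contribute $O(T (\log T)^{1/4})$ in $L^2$. Thus $U_{\alpha\beta} = W_{\alpha\beta} + o(V_T)$ in probability, where
\[W_{\alpha\beta} \coloneqq \sum_{\sigma \in \{0,1\}} \sum_{K \leq k \leq N/K} Y_{k,\sigma}^{(\alpha)} Y_{k,\sigma}^{(\beta)}, \qquad Y_{k,\sigma} \coloneqq \sum_{i = 1}^{N} \xi_k(a_{2i - \sigma}).\]
Here we have also shifted one range of summation by a single index, which costs $O(\sqrt{T \log T})$ in $L^2$.

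We now compare the normalised sums $\widehat{Y}_{k,\sigma} \coloneqq (k/N)^{1/2} Y_{k,\sigma}$ with Gaussians. By \eqref{eqn:mixing},
\[\Eb Y_{k,\sigma} Y_{l,\tau} = N p_{\max\{k,l\}} \one[\sigma = \tau] + O\left(\frac{N}{kl}\right).\]
Let $s \geq 3$ and $k \coloneqq \max\{k_1,\ldots,k_s\}$. The joint cumulant of $\xi_{k_1}(a_{i_1}),\ldots,\xi_{k_s}(a_{i_s})$ is $O_s(1/k)$, since these variables are bounded by $1$ and one of them has $L^1$-norm $O(1/k)$. By \eqref{eqn:mixing}, it is $O_s(\varrho^g)$ if the indices split into two groups more than $g$ apart. Only $O_s(N g^{s-1})$ tuples of indices do not split in this way. Every joint cumulant of order $s$ of the $\widehat{Y}_{k,\sigma}$ is therefore
\[\ll_s g^{s-1} \left(\frac{k}{N}\right)^{\frac{s}{2} - 1} \ll_s K^{-\frac{1}{3}}.\]

Let $G_{k,\sigma}^{(\alpha)}$ be centred jointly Gaussian variables, independent for distinct pairs $(\alpha,\sigma)$, with covariance $N p_{\max\{k,l\}}$ for each pair. We have shown that, after normalisation, each mixed moment of fixed order changes by $O(K^{-1/3})$ when $Y$ is replaced by $G$. Fix $\mathbf{t} = (t_{\alpha\beta}) \in \R^d$. Since
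\[\frac{W_{\alpha\beta}}{N} = \sum_{\sigma} \sum_k \frac{1}{k} \widehat{Y}_{k,\sigma}^{(\alpha)} \widehat{Y}_{k,\sigma}^{(\beta)},\]
this replacement changes the $s$-th moment of $N^{-1} \sum t_{\alpha\beta} W_{\alpha\beta}$ by $O_{s,\mathbf{t}}((\log T)^s K^{-1/3}) = o(1)$.

Let $\rho_j$ be the eigenvalues of the positive semidefinite matrix $(p_{\max\{k,l\}})_{K \leq k,l \leq N/K}$. Schur's test with the weight $k^{-1/2}$ gives $\rho_j \ll 1$, while
\[\sum_j \rho_j^2 = \sum_{K \leq k,l \leq N/K} p_{\max\{k,l\}}^2 \sim \frac{2 \log T}{(\log 2)^2}.\]
After diagonalising, the Gaussian version of $\sum t_{\alpha\beta} W_{\alpha\beta}$ is $N \sum_{\sigma,j} \rho_j Z_{\sigma,j}$. Here the $Z_{\sigma,j}$ are independent copies of $\sum_{\alpha < \beta} t_{\alpha\beta} \zeta_{\alpha} \zeta_{\beta}$, where the $\zeta_{\alpha}$ are independent standard Gaussians. This sum has mean zero and variance
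\[(1 + o(1)) \frac{4N^2 \log T}{(\log 2)^2} |\mathbf{t}|^2 = (1 + o(1)) V_T^2 |\mathbf{t}|^2.\]
For $s \geq 3$, its cumulant of order $s$ is $O_{s,\mathbf{t}}(N^s \log T) = o(V_T^s)$. The method of moments and the Cram\'{e}r--Wold theorem complete the proof.
\end{proof}

Let $Z \coloneqq (\log T)^{1/4}$. The \emph{stem} of a word or of an infinite continued fraction is its shortest initial word $u$ with $q(u) \geq e^{T/2}/Z$, if there is one. A stem is \emph{good} if $q(u) \leq e^{T/2}/\sqrt{Z}$.

\begin{lemma}
\label{lem:coupling}
A uniformly random $w \in \Omega(T)$ can be coupled with a $\Pb$-random $x$ so that, with probability $1 - o(1)$, they have the same stem and this stem is good.
\end{lemma}

\begin{proof}
Appending two digits multiplies $q$ by at least $2$ and by at most four times their product. For each $j \geq 0$, the expansion of $x$ thus has at most one initial word with $2^{-j-1} \leq qZe^{-T/2} < 2^{-j}$, where we include the empty word with $q = 1$. If the stem is not good, then for some $j$, the two digits following this initial word have product at least $2^{j-2} \sqrt{Z}$. By \eqref{eqn:mixing}, this has probability
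\[\ll \sum_{j \geq 0} (2^j \sqrt{Z})^{-\frac{1}{2}} = o(1).\]

It remains to show that $\Pb_T(\text{$w$ has stem $u$}) \sim \Pb[u]$ uniformly over good stems $u$. For a word $v$, write $M(u) = \begin{psmallmatrix} q & q' \\ p & p' \end{psmallmatrix}$ and $M(v) = \begin{psmallmatrix} Q & Q' \\ P & P' \end{psmallmatrix}$. Then
\[\tr M(uv) = qQ \left(\left(1 + \frac{q'}{q} \frac{P}{Q}\right) \left(1 + \frac{p}{q} \frac{Q'}{Q}\right) + O\left(\frac{1}{q^2} + \frac{1}{Q^2}\right)\right).\]
The words $v$ correspond bijectively to the reduced fractions $P/Q \in (0,1)$, with $0 < Q' < Q$ and $PQ' \equiv -1 \pmod{Q}$. By the Weil bound for Kloosterman sums, the points $(P/Q,Q'/Q)$ equidistribute in $[0,1]^2$ as $Q \to \infty$. Since $e^{T/2}/q \geq \sqrt{Z}$ tends to infinity, the number of $v$ for which $\tr M(uv) \leq 2 \cosh \frac{T}{2}$ is asymptotic to
\[\frac{3}{\pi^2} \frac{e^T}{q^2} \int_{0}^{1} \int_{0}^{1} \frac{ds \, dt}{(1 + sq'/q)^2 (1 + tp/q)^2} = \frac{3}{\pi^2} \frac{e^T}{(q + q')(q + p)},\]
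uniformly in $q'/q, p/q \in [0,1]$. On the other hand, $x \in [u]$ exactly when $1/x$ lies between $p/q$ and $(p + p')/(q + q')$, so that
\[\Pb[u] \sim \frac{1}{(q + q')(q + p) \log 2}.\]
The claim follows from \eqref{eqn:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:central}]
By Lemma \ref{lem:typical}, it suffices to treat $\lk(w_{\alpha},w_{\beta})$ for independent random words in $\Omega(T)$. We apply Lemma \ref{lem:coupling} to each word independently. Let $w,w'$ be two of the words, let $x,y$ be the numbers coupled with them, and let $2\nu,2\nu'$ be the numbers of digits in the stems of $x,y$. With probability $1 - o(1)$, the couplings succeed, and in each of $x$ and $y$, the first digit and the digit following the stem are at most $Z$. By \eqref{eqn:Levy}, we may also assume that $|\nu - N|, |\nu' - N| \leq T^{2/3}$.

We compare \eqref{eqn:lkH} with the sum $S_H(\nu,\nu')$ formed from $x$ and $y$. The part $v$ of $w$ or $w'$ that follows the stem has $q(v) \leq 2Z$, so the sum of its digits is at most $2Z$. By \eqref{eqn:Hsplit}, the terms of \eqref{eqn:lkH} with $i > \nu$ or $j > \nu'$ therefore contribute $O(TZ)$. In the other terms, the minima in \eqref{eqn:Hsplit} are the same in both sums, except for those involving $a_{2\nu + 1}$, which contribute $O(TZ)$.

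For $i < \nu$ and $j < \nu'$, the two values of $H_0$ can differ only if a comparison between complete quotients is not decided within the stems. A terminal segment of one stem, determined by one of $i$ and $j$, then occurs in the other expansion at a position determined by the other index. As $x$ and $y$ are independent, the expected number of such pairs $(i,j)$ is $O(T \sum_{m \geq 0} 2^{-m}) = O(T)$. By Markov's inequality, we conclude that with probability $1 - o(1)$,
\[\lk(w,w') = S_H(\nu,\nu') + O(TZ).\]

Finally, $\sum_{i \leq \nu} \lambda(x_{2i}) = \log(x_2 \cdots x_{2\nu+1})$ and $\sum_{j \leq \nu'} \lambda(y_{2j-1}) = \log(y_1 \cdots y_{2\nu'})$ are both equal to $T/2 + O(\log Z)$. Hence
\[\lk(w,w') - \kappa T^2 = S_h(\nu,\nu') + O(TZ).\]
Since $TZ = o(V_T)$, the theorem follows from Lemma \ref{lem:model}.
\end{proof}

\section{Proofs of Theorem \ref{thm:local} and Corollary \ref{cor:4rank}}

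\subsection{Bounds for Weyl Sums}

Theorem \ref{thm:central} describes the Fourier transform of the law of the linking matrix at frequencies of size $1/V_T$. For larger frequencies, we bound
\[W(\theta) \coloneqq \sup_{|f|,|f'| \leq 1} \left|\Eb_T f(w) f'(w') e(\theta \lk^{\ast}(w,w'))\right|.\]
In each of the next two lemmata, we partition the words into classes on which $\lk^{\ast}$ is a bilinear form in binary variables, up to functions of $w$ alone and of $w'$ alone. In the first, we cannot afford to lose a power of $T$, so the length must be nearly constant on each class.

\begin{lemma}
\label{lem:medium}
For $|\theta| \leq g^5/T$, we have that
\[W(\theta) \ll \exp\left(-c \theta^2 T^2 \log T\right) + T^{-c}.\]
\end{lemma}

\begin{proof}
Let $K$ run over the powers of $4$ in $[T^{3/5},T^{9/10}]$, and let $\delta > 0$ be a small absolute constant. For each $K$, cut the first $N$ positions into intervals of length $2\lfloor \delta K \rfloor$, and call every second complete interval a \emph{$K$-block}. A $K$-block is \emph{active} if exactly two of its digits lie in $[K,4K)$, their positions have opposite parities, and one lies in $[K,2K)$ while the other lies in $[3K,4K)$.

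By \eqref{eqn:mixing} and inclusion--exclusion, a block is active with $\Pb$-probability at least $c\delta^2 - O(\delta^3) \gg 1$. Also by \eqref{eqn:mixing}, the joint law of the $K$-blocks is within a factor $1 + o(1)$ of the product of their laws. Chernoff's inequality, \eqref{eqn:domination}, and Lemma \ref{lem:typical} now show that with overwhelming probability, a word in $\Omega(T)$ has $|n - N| \leq T^{2/3}$ and at least $cT/K$ active $K$-blocks for every $K$. We discard all other words.

Exchanging the two distinguished digits of an active block does not change which blocks are active, for any $K$. These exchanges involve disjoint positions, so they partition the words into classes. A word in a given class is specified by one binary variable $\e_i$ for each active block $i$, where $\e_i = 1$ if the larger distinguished digit is at the odd position.

As a function of a single digit $a$, the trace of $M(w)$ is proportional to $a + \gamma$ for some $\gamma \in [0,2]$. An exchange in a $K$-block therefore multiplies the trace by $1 + O(1/K)$, and the length varies on a class by
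\[\ll \sum_K \frac{T}{K^2} \ll T^{-\frac{1}{5}}.\]
By \eqref{eqn:count}, we may discard the classes not contained in $\Omega(T)$ at the cost of an error $O(T^{-1/5})$. Conditionally on $w$ and $w'$ lying in two given remaining classes, their binary variables $\e_i$ and $\e_j'$ are independent and uniform.

There are $O(T^{2/5})$ variable digits in each word, so only $O(T^{4/5} g^2)$ of the indicators in $\lk^{\ast}$ can depend on both $\e$ and $\e'$. Removing these changes $\theta \lk^{\ast}$ by $O(T^{-1/10})$. A minimum in \eqref{eqn:lkaligned} can depend on both $\e$ and $\e'$ only if it compares distinguished digits belonging to the same $K$. Let $i$ and $j$ be active $K$-blocks of $w$ and $w'$, with distinguished digits $a^- < a^+$ and $b^- < b^+$. The two minima that compare these digits have sum
\[a^- + b^- + \left(\min\{a^+,b^+\} - \max\{a^-,b^-\}\right) \one[\e_i = \e_j'].\]
Since $\one[\e_i = \e_j'] = 1 - \e_i - \e_j' + 2\e_i \e_j'$, the coefficient of $\e_i \e_j'$ lies in $[2K,6K]$. We may thus apply Lemma \ref{lem:bilinear} with $\gg \log T$ values of $s$, for each of which $K_s N_s \gg T$. This gives the bound $\exp(-c \min\{1,\theta^2 T^2\} \log T)$ on each pair of classes, as required.
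\end{proof}

\begin{lemma}
\label{lem:large}
For $g^5/T \leq |\theta| \leq \frac{1}{2}$, we have that $W(\theta) \ll_B T^{-B}$ for every $B > 0$.
\end{lemma}

\begin{proof}
Let $g^2 \leq k < 2g^2$. A position $i \equiv 1 \pmod{4g}$ with $g < i \leq N$ is a \emph{$k$-site} of $w$ if
\[a_i \in \{2k,2k+1\}, \qquad (a_{i-1},a_{i+1}) = (1,2), \qquad a_t < 2g^2 \quad \text{for $0 < |t - i| \leq g$.}\]
We define the $k$-sites $j$ of $w'$ in the same way, but with $(b_{j-1},b_{j+1}) = (2,1)$. By \eqref{eqn:mixing}, each such position is a $k$-site with $\Pb$-probability $\gg k^{-2} \gg g^{-4}$. As in the previous proof, we may restrict to words that have $|n - N| \leq T^{2/3}$ and at least $cT/g^5$ $k$-sites for every $k$. Changing the digit at a $k$-site between $2k$ and $2k + 1$ does not change the sites. We again obtain classes of words, now parametrised by writing $a_i = 2k + \e_i$ and $b_j = 2k + \e_j'$ at the $k$-sites.

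We claim that no indicator in $\lk^{\ast}$ depends on both $\e$ and $\e'$. Consider the indicator indexed by $(i,j)$, and suppose that $i + t$ and $j + t'$ are sites, where $0 \leq t,t' \leq g$. These are the only sites in the two windows.
\begin{itemize}
\item If $t \neq t'$, then $a_{i+t} > b_{j+t}$ and $a_{i+t'} < b_{j+t'}$ for all values of the variables, so the indicator is constant.
\item If $t = t' \geq 2$, then the digits at offset $t - 1$ differ, so the indicator is determined before the sites are reached.
\item If $t = t' = 1$, then $i$ and $j$ are even and $a_i = 1 < 2 = b_j$, so the indicator vanishes.
\item If $t = t' = 0$, then $i$ and $j$ are odd and $a_{i+1} = 2 > 1 = b_{j+1}$, so the indicator vanishes.
\end{itemize}
A minimum depends on both $\e$ and $\e'$ only if it compares two $k$-sites with the same $k$, in which case it equals $2k + \e_i \e_j'$. Up to functions of $\e$ alone and of $\e'$ alone, $\lk^{\ast}$ is therefore the bilinear form of Lemma \ref{lem:bilinear} with $c_{ij} = 1$, with $g^2$ values of $s$, and with $|\theta| N_s \gg 1$.

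It remains to compare the counting measure on a class $\OO$ with a product measure. As a function of $a_i$, the continuant $q(w)$ is proportional to
\[a_i + [0;a_{i-1},\ldots,a_1] + [0;a_{i+1},\ldots,a_{2n}].\]
When $i$ is a site, the two continued fractions vary by $O(2^{-g})$ on $\OO$. Hence $q(w)^{-2}$ is proportional on $\OO$, up to a factor $1 + o(1)$, to $\prod_i \tau_i^{\e_i}$ for some constants $\tau_i \in [\frac{1}{4},1]$. Let $\mu_{\OO}$ be the product probability measure proportional to this expression, under which each $\e_i$ has mean in $[\frac{1}{5},\frac{1}{2}]$. Let $m(\OO) \coloneqq \sum_{w \in \OO} q(w)^{-2}$. Then
\[\frac{\one[\ell(w) \leq T]}{\mu_{\OO}(w)} \ll e^T m(\OO) \quad \text{for $w \in \OO$.}\]
We absorb these quotients into $f$ and $f'$. By Lemma \ref{lem:bilinear} and \eqref{eqn:count}, a pair of classes $\OO,\OO'$ contributes $O(m(\OO) m(\OO') e^{-cg^2})$ to $W(\theta)$. Since $q(w)^{-2} \asymp \Pb[w]$, we have that $\sum_{\OO} m(\OO) \ll T$, and the result follows.
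\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

\begin{proof}[Proof of Theorem \ref{thm:local}]
For $\boldsymbol{\theta} \in \R^d$, let $\Phi(\boldsymbol{\theta}) \coloneqq \Eb_T e(\boldsymbol{\theta} \cdot \lk^{\ast}(\mathbf{w}))$, so that
\begin{equation}
\label{eqn:inversion}
\Pb_T(\lk^{\ast}(\mathbf{w}) = \mathbf{m}) = \int_{[-\frac{1}{2},\frac{1}{2}]^d} \Phi(\boldsymbol{\theta}) e(-\boldsymbol{\theta} \cdot \mathbf{m}) \, d\boldsymbol{\theta}.
\end{equation}
Conditioning on all words other than $w_{\alpha}$ and $w_{\beta}$ shows that $|\Phi(\boldsymbol{\theta})| \leq W(\theta_{\alpha\beta})$ for every $\alpha < \beta$. Fix $C \geq 1$. Applying Lemmata \ref{lem:medium} and \ref{lem:large} to the largest coordinate of $\boldsymbol{\theta}$, we see that the region $|\boldsymbol{\theta}|_{\infty} > C/V_T$ contributes
\[\ll \frac{e^{-cC^2}}{V_T^d} + T^{-c} \left(\frac{g^5}{T}\right)^d + T^{-d-1} = \frac{e^{-cC^2} + o(1)}{V_T^d}\]
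to \eqref{eqn:inversion}. In the remaining region, we substitute $\boldsymbol{\theta} = \mathbf{t}/V_T$. By Theorem \ref{thm:central} and \eqref{eqn:transfer},
\[\Eb_T e(\mathbf{t} \cdot z_T(\lk^{\ast}(\mathbf{w}))) \to e^{-2\pi^2 |\mathbf{t}|^2}.\]
By dominated convergence, this region contributes
\[\frac{1}{V_T^d} \left(\int_{[-C,C]^d} e^{-2\pi^2 |\mathbf{t}|^2} e(-\mathbf{t} \cdot z_T(\mathbf{m})) \, d\mathbf{t} + o(1)\right),\]
uniformly in $\mathbf{m}$. Letting $T$ and then $C$ tend to infinity, we deduce that
\[\Pb_T(\lk^{\ast}(\mathbf{w}) = \mathbf{m}) = \frac{1}{(\sqrt{2\pi} V_T)^d} \left(\exp\left(-\frac{|z_T(\mathbf{m})|^2}{2}\right) + o(1)\right),\]
again uniformly. We conclude by applying \eqref{eqn:transfer} with $\MM = \{\mathbf{m}\}$ and $B = d + 1$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:4rank}}

\begin{proof}[Proof of Corollary \ref{cor:4rank}]
Fix a modulus $k$. We sum Theorem \ref{thm:local} over those $\mathbf{m}$ in one residue class with $|z_T(\mathbf{m})| \leq C$, and then let $C$ grow. This shows that each of the $k^d$ classes has lower density at least $k^{-d}$, which proves the first assertion.

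The second assertion follows from the standard analogue for links of R\'{e}dei's formula (see \cite{Mor12}), whose proof we recall. The group $\HH(\mathbf{A})$ is presented by the symmetrised Seifert matrix of a connected Seifert surface. Choose a basis for the first homology of this surface consisting of a symplectic family followed by the first $r - 1$ boundary components. The matrix then takes the form
\[\begin{pmatrix} P & 2D \\ 2D^{\top} & 2\Lambda \end{pmatrix},\]
where $\det P$ is odd, $\Lambda_{\alpha\beta} = \lk(A_{\alpha},A_{\beta})$ for $\alpha \neq \beta$, and
\[\Lambda_{\alpha\alpha} = -\sum_{\substack{1 \leq \beta \leq r \\ \beta \neq \alpha}} \lk(A_{\alpha},A_{\beta}).\]
Over the $2$-adic integers, this matrix is equivalent to $P \oplus (2\Lambda - 4D^{\top} P^{-1} D)$. Hence the dimension of $2\HH(\mathbf{A})/4\HH(\mathbf{A})$ is the corank of $\Lambda$ modulo $2$. The map $\lk(\mathbf{A}) \mapsto \Lambda$ induces a bijection from $\Fb_2^d$ to the symmetric $(r-1) \times (r-1)$ matrices over $\Fb_2$, so the first assertion with $k = 2$ completes the proof.
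\end{proof}

\begin{thebibliography}{Moz13}

\bibitem[BW83]{BW83} J.~S.~Birman and R.~F.~Williams, Knotted periodic orbits in dynamical systems I: Lorenz's equations, \textit{Topology} \textbf{22} (1983), 47--82.

\bibitem[Boc07]{Boc07} F.~P.~Boca, Products of matrices $\begin{bsmallmatrix} 1 & 1 \\ 0 & 1 \end{bsmallmatrix}$ and $\begin{bsmallmatrix} 1 & 0 \\ 1 & 1 \end{bsmallmatrix}$ and the distribution of reduced quadratic irrationals, \textit{J. Reine Angew. Math.} \textbf{606} (2007), 149--165.

\bibitem[CL12]{CL12} M.~Chas and S.~P.~Lalley, Self-intersections in combinatorial topology: statistical structure, \textit{Invent. Math.} \textbf{188} (2012), 429--463.

\bibitem[CS23]{CS23} S.~Coles and R.~Sharp, Helicity, linking and the distribution of null-homologous periodic orbits for Anosov flows, \textit{Nonlinearity} \textbf{36} (2023).

\bibitem[Con95]{Con95} G.~Contreras, Average linking numbers of closed orbits of hyperbolic flows, \textit{J. London Math. Soc.} \textbf{51} (1995), 614--624.

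\bibitem[DIT17]{DIT17} W.~Duke, \"{O}.~Imamo\={g}lu, and \'{A}.~T\'{o}th, Modular cocycles and linking numbers, \textit{Duke Math. J.} \textbf{166} (2017), 1179--1210.

\bibitem[Fai92]{Fai92} C.~Faivre, Distribution of L\'{e}vy constants for quadratic numbers, \textit{Acta Arith.} \textbf{61} (1992), 13--34.

\bibitem[Ger84]{Ger84} F.~Gerth III, The $4$-class ranks of quadratic fields, \textit{Invent. Math.} \textbf{77} (1984), 489--515.

\bibitem[Ghy07]{Ghy07} \'{E}.~Ghys, Knots and dynamics, in \textit{International Congress of Mathematicians, Madrid 2006, Vol.~I}, European Mathematical Society, 2007, 247--277.

\bibitem[G\"{o}t79]{Got79} F.~G\"{o}tze, Asymptotic expansions for bivariate von Mises functionals, \textit{Z. Wahrsch. Verw. Gebiete} \textbf{50} (1979), 333--355.

\bibitem[IK02]{IK02} M.~Iosifescu and C.~Kraaikamp, \textit{Metrical Theory of Continued Fractions}, Kluwer, 2002.

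\bibitem[JS23]{JS23} J.~Jung and N.~T.~Sardari, Intersecting geodesics on the modular surface, \textit{Algebra Number Theory} \textbf{17} (2023), 1325--1357.

\bibitem[Lal14]{Lal14} S.~P.~Lalley, Statistical regularities of self-intersection counts for geodesics on negatively curved surfaces, \textit{Duke Math. J.} \textbf{163} (2014), 1191--1261.

\bibitem[Mor12]{Mor12} M.~Morishita, \textit{Knots and Primes: An Introduction to Arithmetic Topology}, Springer, 2012.

\bibitem[Moz13]{Moz13} C.~J.~Mozzochi, Linking numbers of modular geodesics, \textit{Israel J. Math.} \textbf{195} (2013), 71--95.

\bibitem[Ric21]{Ric21} J.~Rickards, Computing intersections of closed geodesics on the modular curve, \textit{J. Number Theory} \textbf{225} (2021), 374--408.

\bibitem[Sar10]{Sar10} P.~Sarnak, Linking numbers of modular knots, \textit{Commun. Math. Anal.} \textbf{8} (2010), 136--144.

\bibitem[Sim25]{Sim25} C.-L.~Simon, Linking numbers of modular knots, \textit{Geom. Topol.} \textbf{29} (2025); arXiv:2211.05957.

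\end{thebibliography}

\end{document}
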